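\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newenvironment{proof}[1][Proof]{\par\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\par\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}

\title{Instability of thin galaxies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fridman and Polyachenko proposed that very flat or very elongated elliptical
galaxies do not exist because they would be unstable to bending. We prove that
such a limit of thinness exists for steady states of the three-dimensional
Vlasov--Poisson system, under bounds on their concentration and on their Fisher
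information in velocity. Every sufficiently thin non-rotating state has a
purely growing mode. Neither spatial symmetry nor integrability of the orbits
is required. Thin axisymmetric discs with bounded tidal forces are unstable
however they rotate. The proof combines a continuation argument for a family of
dispersion operators with the virial identities, which force the bending energy
to be negative. For bounded states the growing modes give nonlinear orbital
instability. The results apply to the flat Kuzmin--Kutuzov models, whose
instability was known from numerical computations.
\end{abstract}

\section{Introduction}

This paper concerns the instability of strongly flattened or elongated stellar
systems. Their evolution is governed by the Vlasov--Poisson system
\begin{equation}\label{VP}
\partial_tf+v\cdot\nabla_xf-\nabla U_f\cdot\nabla_vf=0,\qquad
U_f=N*\rho_f,\qquad \rho_f=\int f\,dv,
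\end{equation}
where $x,v\in\R^3$ and $N(x)=-1/|x|$. Elliptical galaxies with axis ratios more
extreme than about $3:1$ are not observed. Fridman and Polyachenko \cite{FP}
proposed that thin systems without rotation are in general unstable to bending.
The problem is discussed in \cite{M92} and \cite[Section 6.3]{M99}.

By a \emph{galaxy} we mean a steady solution $0\le f_0\in C^1(\R^6)$ of
(\ref{VP}) of finite positive mass, with density $\rho$ and potential $U$, such
that:

i) $\nabla^2U$ is bounded, and $E=\frac12|v|^2+U\le0$ wherever $f_0>0$;

ii) the Fisher information
$\iota(x)=\int_{\{f_0>0\}}|\nabla_vf_0|^2/f_0\,dv$ is bounded.

\noindent Every compactly supported $C^2$ steady state with $E\le0$ on its
support is a galaxy. We call a galaxy \emph{normalized} if
\[
\int\rho\,dx=1,\qquad\int|x|^{1/2}\rho\,dx\le1 .
\]
When the moment is finite, this is a choice of units. Write
$x=(y,z)\in\R^2\times\R$ and $\omega(x)=(1+|x|)^{-6}$. We use the quantities
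\begin{gather*}
h^2=\int z^2\rho\,\omega\,dx,\qquad I=\int\iota\,\omega\,dx,\qquad
\tau=h\sqrt I,\\
\Theta=\sup_x\int\Big(\frac1{|x-x'|}+\frac{|z|}{|x-x'|^2}\Big)\rho(x')\,dx' .
\end{gather*}
Here $h$ is the thickness and $\Theta$ measures the concentration. The number
$I^{-1/2}$ is the velocity scale on which $f_0$ varies, so $\tau$ is a time for
crossing the thickness. The weight $\omega$ allows extended tails.

The linearization of (\ref{VP}) is
\begin{equation}\label{LVP}
\partial_tg+Dg=\nabla U_g\cdot\nabla_vf_0,\qquad
D=v\cdot\nabla_x-\nabla U\cdot\nabla_v .
\end{equation}
A \emph{purely growing mode} is a weak solution $e^{\lambda t}g(x,v)$ with
$\lambda>0$ and $0\ne g\in L^1$. A galaxy is \emph{non-rotating} if
$f_0(x,-v)=f_0(x,v)$. It is \emph{mirror symmetric} if it is invariant under
$(z,v_3)\mapsto(-z,-v_3)$.

\begin{theorem}\label{T1}
There are absolute constants $\varepsilon_0,c_0>0$ such that every normalized
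non-rotating galaxy with
\begin{equation}\label{crit}
\Theta^{32}\,\tau\le\varepsilon_0
\end{equation}
has a purely growing mode with $\lambda>c_0\Theta^{-1/2}$. If the galaxy is
mirror symmetric, the mode can be taken to be a bending mode, that is, with
$U_g$ odd in $z$.
\end{theorem}

For orientation, in a self-gravitating disc one expects $\Theta\sim1$ and
velocity dispersions at least of order $h^{1/2}$, so that $I\lesssim h^{-1}$.
In a needle one expects $\Theta\sim\log(1/h)$ and $I\lesssim1$. The following
immediate consequence of Theorem \ref{T1} includes both regimes.

\begin{corollary}[maximal flattening]\label{C1}
For $K\ge1$ and $\alpha<2$ there is $h_0>0$ with the following property. If a
normalized non-rotating galaxy satisfies $\Theta\le K\log(2/h)$ and
$I\le Kh^{-\alpha}$ and has no purely growing mode, then $h\ge h_0$.
\end{corollary}

We now describe the earlier work. The bending, or fire-hose, instability was
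found by Toomre \cite{T66} for an infinite sheet of zero thickness. Infinite
slabs were studied in \cite{KMC,A}. The proposal in \cite{FP} rests on the
explicit spectra of homogeneous spheroids. For inhomogeneous systems of finite
mass the evidence comes from approximate theories and from simulations
\cite{MH,MS,S96,SV}, and recently from numerical linear response \cite{TPP}. The
mathematical theory, surveyed in \cite{R23}, deals mainly with spheres. For
these there are nonlinear stability theorems \cite{LMR} and instability criteria
\cite{GL}. Discs of zero thickness have been studied under perturbations within
their plane \cite{R99}. We know of no earlier proof that a finite-mass
inhomogeneous system of positive thickness is unstable to bending.

Rotation changes the picture, because a cold disc rotating in one sense can be
stable to bending \cite{HT}. Such a disc is exposed instead to the Jeans
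instability \cite{T64}. The next theorem says that a thin disc cannot avoid
both. We call $f_0$ \emph{axisymmetric} if it is invariant under rotations about
the $z$-axis and under reversal of the meridional part of the velocity. This
holds for every function of $E$ and $L=x_1v_2-x_2v_1$.

\begin{theorem}\label{T2}
For all $K,\Lambda\ge1$ there is $\varepsilon>0$ such that every normalized
axisymmetric galaxy with
\[
\Theta\le K,\qquad\sup|\nabla\nabla_yU|\le K,\qquad\tau\le\varepsilon
\]
has an axisymmetric purely growing mode with $\lambda>\Lambda$.
\end{theorem}

The derivative $\partial_z^2U$, which is large in a thin disc, is not
restricted. The linear instabilities persist in the nonlinear system.

\begin{theorem}\label{T3}
Let $f_0$ be a bounded galaxy with a purely growing mode. There are
$\theta_0,C>0$ and $g_0\in C_c^\infty(\{f_0>0\})$ such that, for all small
$\delta>0$, the solution of (\ref{VP}) with data $f_0+\delta g_0\ge0$ satisfies
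\[
\inf_{O\in O(3),\ b\in\R^3}\big\|f(t)-f_0(Ox+b,Ov)\big\|_{L^1}\ge\theta_0
\]
at some time $t\le C|\log\delta|$.
\end{theorem}

We verify the hypotheses for a standard family of galaxy models. The
Kuzmin--Kutuzov spheroids \cite{KK,DZ} run from the isochrone sphere
($\beta=1$) to a flat disc ($\beta\to0$). Their instability was computed
numerically in \cite{SV,TPP}. Let $f_\beta(E,L)$ be the non-rotating model
recalled in Section 4.

\begin{theorem}\label{T4}
Let $\mu$ be an odd $C^2$ function with $|\mu|\le1$ and $\mu''$ bounded. For all
small $\beta>0$ the model $(1+\mu(L))f_\beta$ is linearly and nonlinearly
unstable. It has an axisymmetric purely growing mode whose growth rate tends to
infinity as $\beta\to0$. For $\mu=0$ it has a purely growing bending mode.
\end{theorem}

The proofs use self-adjoint dispersion operators $\mathcal A^\lambda$, whose
kernels give growing modes. They are positive for large $\lambda$, so one
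negative direction at one value of $\lambda$ is enough. The difficulty is that
$\mathcal A^\lambda$ involves averages along orbits which are unknown and may be
chaotic. We test it on a vertical translation whose amplitude varies along the
galaxy. The result is an explicit bending energy plus a product of two
remainders, and only this product involves the orbits. It is $O(\tau)$. The
virial identities show that the bending energy of a horizontal plane wave is
negative, whatever the distribution of mass.

The continuation in $\lambda$ is due to Goodman \cite{G} for non-rotating
stellar systems, and was used by Guo and Lin \cite{GL} for spheres. In Lin
\cite{L} it is combined with an expansion around the translation mode, for
dispersive solitary waves. Our displacement field is the Kirchhoff--Love field
of plate theory, and the bending energy has the form familiar from sheets of
zero thickness \cite{T66,HT}. The steps that we believe to be new are the use
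of the virial identities in Lemma \ref{Lvir} and the error bound in Proposition
\ref{Pbend}.

Section 2 proves Theorem \ref{T1} and Section 3 proves Theorem \ref{T2}. Section
4 treats the Kuzmin--Kutuzov models. Section 5 discusses the hypotheses and some
open questions. Theorem \ref{T3} is proved in the Appendix.

\section{Non-rotating galaxies}

Let $f_0$ be a normalized galaxy and $\Theta\le K<\infty$. In this section
$c,C>0$ are absolute constants. We write $B_R=\{|x|<R\}$ and
$\langle a\rangle=\iint af_0\,dx\,dv$. A prime denotes evaluation at $x'$, and
\[
X=x-x',\qquad[b]=b(x)-b(x'),\qquad dm=\rho\rho'\,dx\,dx' .
\]
Quadratic forms are extended to complex functions by adding their values on the
real and imaginary parts. The definitions give
\begin{equation}\label{basic}
h\le1,\qquad\int_{|x|\ge R}\rho\le R^{-1/2},\qquad
|v|^2\le2K\ \text{ on }\operatorname{supp}f_0 .
\end{equation}
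In particular $\rho\in C^1$, and $B_4$ carries at least half of the mass.
Jensen's inequality gives $\Theta\ge\int\rho/|x|\ge1$. Since
$3\rho=-\int v\cdot\nabla_vf_0\,dv\le(2K\rho\iota)^{1/2}$, we also have
\begin{equation}\label{CR}
KI\ge c,\qquad h\le CK^{1/2}\tau .
\end{equation}

\subsection{The dispersion operators}

Let $\Phi_t$ be the flow of $D$. It is $C^1$ and symplectic, and it preserves
$f_0$. Hence $\langle Da\rangle=0$ for $a\in C^1$ with bounded support in $x$.
On functions which vanish where $f_0=0$, put $\|g\|_*^2=\iint g^2/f_0$. The
group $T(t)g=g\circ\Phi_{-t}$ is unitary for this norm. Therefore
\[
\cR_\lambda=(\lambda+D)^{-1}=\int_0^\infty e^{-\lambda t}T(t)\,dt
\]
satisfies, for $\lambda>0$,
\begin{equation}\label{res}
\Big|\iint a\,\cR_\lambda g\Big|\le\lambda^{-1}\langle a^2\rangle^{1/2}\|g\|_* .
\end{equation}
Let $\cH=\dot H^1(\R^3)\subset L^6$, with inner product
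$(\phi,\tilde\phi)=\frac1{4\pi}\int\nabla\phi\cdot\nabla\tilde\phi$. Put
$B\phi=\nabla\phi\cdot\nabla_vf_0$, so that
$\|B\phi\|_*^2\le\int\iota|\nabla\phi|^2$. Define $\mathcal A^\lambda$ on $\cH$
by
\[
(\mathcal A^\lambda\phi,\tilde\phi)=(\phi,\tilde\phi)
+\iint\tilde\phi\,\cR_\lambda B\phi,\qquad
a_\lambda(\phi)=(\mathcal A^\lambda\phi,\phi).
\]

\begin{lemma}\label{Lcont}
Assume one of the following:

(a) $f_0$ is non-rotating and $\cH_0=\cH$;

(b) $f_0$ is non-rotating and mirror symmetric, and $\cH_0$ is the subspace of
functions odd in $z$;

(c) $f_0$ is axisymmetric and $\cH_0$ is the subspace of axisymmetric functions.

\noindent If $a_{\lambda_0}(\phi)<0$ for some $\lambda_0>0$ and
$\phi\in\cH_0$, then there is a purely growing mode with $\lambda>\lambda_0$ and
$U_g\in\cH_0$.
\end{lemma}

\begin{proof}
Since $\rho\in L^{3/2}$, the embedding $\cH\to L^2(\rho\,dx)$ is compact. By
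(\ref{res}), $\mathcal A^\lambda-1$ is compact and has norm $O(1/\lambda)$. It is
norm continuous in $\lambda$ by the resolvent identity. It commutes with the
orthogonal symmetries of $f_0$, so it preserves $\cH_0$.

Let $P=1$ in cases (a) and (b), and $P=\operatorname{diag}(1,-1,1)$ in case (c).
The map $(x,v)\mapsto(Px,-Pv)$ preserves $f_0$ and the elements of $\cH_0$. It
reverses the flow and the bracket
$\{a,b\}=\nabla_xa\cdot\nabla_vb-\nabla_va\cdot\nabla_xb$. Take
$\phi,\tilde\phi\in C_c^\infty\cap\cH_0$. We integrate by parts in $v$, change
variables by $\Phi_t$, and then apply this map:
\[
\iint\tilde\phi\,T(t)B\phi=-\langle\{\phi,\tilde\phi\circ\Phi_t\}\rangle
=-\langle\{\phi\circ\Phi_{-t},\tilde\phi\}\rangle
=-\langle\{\tilde\phi,\phi\circ\Phi_t\}\rangle .
\]
By density, $\mathcal A^\lambda$ is self-adjoint on $\cH_0$.

The bottom of its spectrum is continuous in $\lambda$, negative at $\lambda_0$
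and positive for large $\lambda$. So it vanishes at some $\lambda>\lambda_0$, and
by compactness $\mathcal A^\lambda\phi=0$ for some $0\ne\phi\in\cH_0$. Put
$g=\cR_\lambda B\phi$. From $\|g\|_*<\infty$ we get $g\in L^1$ and
$\rho_g\in L^1\cap L^2$. The equation $\mathcal A^\lambda\phi=0$ says that
$\Delta\phi=4\pi\rho_g$. Thus $\phi=U_g$, and $e^{\lambda t}g$ solves
(\ref{LVP}).
\end{proof}

\subsection{The bending energy}

For functions $b,\tilde b\in C^1(\R^3)$ with bounded gradients, define
\[
\cQ(b,\tilde b)=\frac12\iint\frac{[b][\tilde b]}{|X|^3}\,dm
-\langle(v\cdot\nabla b)(v\cdot\nabla\tilde b)\rangle,\qquad\cQ(b)=\cQ(b,b).
\]
The first term is the restoring effect of gravity. The second is the
centrifugal effect of stars moving along a bent sheet.

\begin{lemma}\label{Lvir}
For $j=1,2,3$ we have $\cQ(b,x_j)=0$. Moreover,
\begin{align}
\cQ(e^{ix_j})&=-\frac12\iint\frac{X_j^2-4\sin^2(X_j/2)}{|X|^3}\,dm,\label{wave}\\
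\cQ(zb)&\le\frac12\iint\frac{zz'[b]^2}{|X|^3}\,dm\qquad
\text{for real }b\in C_c^1 .\label{gs}
\end{align}
\end{lemma}

\begin{proof}
For $b\in C_c^1$, the identity $\langle D(bv_j)\rangle=0$ and symmetrization give
\[
\langle v_j\,v\cdot\nabla b\rangle=\int\rho\,b\,\partial_jU
=\frac12\iint\frac{[b]X_j}{|X|^3}\,dm .
\]
A general $b$ is a pointwise limit, together with its gradient, of functions in
$C_c^1$ with uniformly bounded gradients. So $\cQ(b,x_j)=0$ by dominated
convergence. Subtracting $\cQ(x_j)=0$ from $\cQ(e^{ix_j})$ cancels the term
$\langle v_j^2\rangle$ and gives (\ref{wave}). For (\ref{gs}), subtract
$\cQ(zb^2,z)=0$ from $\cQ(zb)$ and use
\[
[zb]^2-[z][zb^2]=zz'[b]^2,\qquad(D(zb))^2-Dz\,D(zb^2)=z^2(Db)^2 .
\]
\end{proof}

\subsection{The bending estimate and proof of Theorem \ref{T1}}

The next proposition compares $a_\lambda$ with $\cQ$. It holds for rotating
galaxies as well.

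\begin{proposition}\label{Pbend}
Let $R\ge1$, $0<\lambda\le K^{1/2}$ and $u\in C_c^\infty(B_R)$. Put
\[
\xi=u\,e_3-z\nabla u,\qquad\zeta=\xi_3=u-z\partial_zu,\qquad
\phi=-N*\operatorname{div}(\rho\xi).
\]
Then $\phi\in\cH$ and
\begin{equation}\label{bend}
a_\lambda(\phi)\le\cQ(\zeta)+\lambda^2\int\rho|\zeta|^2
+CR^7K^2\lambda^{-1}\tau\,\|u\|_{C^3}^2 .
\end{equation}
\end{proposition}

We first deduce the theorem.

\medskip
\begin{proof}[Proof of Theorem \ref{T1}]
Take $K=\Theta$. The function $t^2-4\sin^2(t/2)$ is nonnegative, and it is at
least $ct^4$ for $|t|\le8$. Also $X_1^4+X_2^4\ge\frac13|X|^4-X_3^4$. So
(\ref{wave}) gives
\[
\sum_{j=1}^2\cQ(e^{ix_j})\le
-c\iint_{B_4\times B_4}\Big(\frac{|X|}3-|z|-|z'|\Big)dm .
\]
By the Cauchy--Schwarz inequality,
\[
\frac1{16}\le\Big(\iint_{B_4\times B_4}dm\Big)^2
\le\Theta\iint_{B_4\times B_4}|X|\,dm .
\]
Hence $\sum_{j=1}^2\cQ(e^{ix_j})\le-c_1/\Theta+Ch$, with an absolute constant
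$c_1>0$.

Fix a radial $\chi\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$. Apply
Proposition \ref{Pbend} to $u_j=\chi(x/R)e^{ix_j}$, $j=1,2$, and denote the
resulting functions by $\zeta_j,\phi_j$. We have
$\|u_j\|_{C^3}+\|\zeta_j\|_{C^1}\le C$, and $\zeta_j=e^{ix_j}$ on $B_{R/2}$. So
(\ref{basic}) gives
\[
|\cQ(\zeta_j)-\cQ(e^{ix_j})|\le C\Theta\int_{|x|\ge R/2}\rho
\le C\Theta R^{-1/2}.
\]
Therefore
\[
\sum_{j=1}^2a_\lambda(\phi_j)\le-\frac{c_1}\Theta
+C\big(\Theta R^{-1/2}+\lambda^2+h+R^7\Theta^2\lambda^{-1}\tau\big).
\]
Choose $R=C_1\Theta^4$ and $\lambda=c_0\Theta^{-1/2}$, with $C_1$ large and $c_0$
small. The first two error terms then add up to at most $c_1/(2\Theta)$. By
(\ref{CR}), the last two are at most $C\Theta^{31}\tau\le C\varepsilon_0/\Theta$.
For small $\varepsilon_0$ the sum is negative, and Lemma \ref{Lcont}(a) applies to
the real or imaginary part of some $\phi_j$. If $f_0$ is mirror symmetric, then
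$\phi_j$ is odd in $z$ because $u_j$ is even, and Lemma \ref{Lcont}(b) applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pbend}]
We may assume that $u$ is real and $\|u\|_{C^3}\le1$. Then
$\|\xi\|_{C^2}\le CR$. The Jacobian matrix $\nabla\xi$ equals $-z\nabla^2u$ plus
an antisymmetric matrix, so
\begin{equation}\label{strain}
p\cdot\nabla\xi\,p=-z\,\nabla^2u(p,p)\qquad(p\in\R^3).
\end{equation}
Since $\operatorname{div}(\rho\xi)\in C_c$, we have $\phi\in C^1\cap\cH$. The
usual formulas for the derivatives of a Newtonian potential give
\begin{gather}
\phi=-\xi\cdot\nabla U+\psi,\qquad
\psi(x)=\int\frac{X\cdot[\xi]}{|X|^3}\,\rho'\,dx',\label{psi}\\
\nabla\phi+\nabla^2U\,\xi=\int\nabla^2N(X)[\xi]\,\rho'\,dx',\qquad
\nabla^2N(X)=\frac1{|X|^3}-\frac{3X\otimes X}{|X|^5}.\label{tidal}
\end{gather}
No local term appears in (\ref{tidal}), because $[\xi]$ vanishes at $x'=x$.

\emph{Step 1: an exact formula.} Put
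\[
\eta=(\lambda+D)\xi,\qquad F=(\lambda+D)\eta+\nabla^2U\,\xi+\nabla\phi,\qquad
H=\operatorname{div}_v(f_0F),
\]
and let $g_1=-\operatorname{div}_x(f_0\xi)-\operatorname{div}_v(f_0\eta)$. For a
test function $w$ we have
\[
\nabla_xDw=D\nabla_xw-\nabla^2U\,\nabla_vw,\qquad
\nabla_vDw=D\nabla_vw+\nabla_xw .
\]
Together with $\langle Da\rangle=0$, these give
\begin{align*}
\iint g_1(\lambda-D)w
&=\langle(\xi\cdot\nabla_x+\eta\cdot\nabla_v)(\lambda-D)w\rangle\\
&=\langle((\lambda+D)\xi-\eta)\cdot\nabla_xw\rangle
+\langle((\lambda+D)\eta+\nabla^2U\,\xi)\cdot\nabla_vw\rangle\\
&=\langle(F-\nabla\phi)\cdot\nabla_vw\rangle .
\end{align*}
Thus $(\lambda+D)g_1=B\phi-H$. As $g_1\in C_c$, uniqueness for the transport
equation gives $g_1=\cR_\lambda(B\phi-H)$. Since
$\rho_{g_1}=-\operatorname{div}(\rho\xi)$, we have
$(\phi,\phi)=-\iint\phi g_1$, and so
\[
a_\lambda(\phi)=\iint\phi\,\cR_\lambda H .
\]
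Now take $w=-\xi\cdot v-\lambda zu$. By (\ref{strain}),
\[
(\lambda-D)w=-\xi\cdot\nabla U-z(\lambda-v\cdot\nabla_x)^2u .
\]
By (\ref{psi}), $\phi=(\lambda-D)w+r$ with
$r=\psi+z(\lambda-v\cdot\nabla_x)^2u$. Finally,
$\iint wH=-\langle F\cdot\nabla_vw\rangle=\langle F\cdot\xi\rangle$. Hence
\begin{equation}\label{exact}
a_\lambda(\phi)=\langle F\cdot\xi\rangle+\iint r\,\cR_\lambda H .
\end{equation}

\emph{Step 2: two kernel bounds.} Let $d=|z|\omega^{1/2}$, so that
$\int\rho d^2=h^2$, and let $\Gamma=1+1/|X|$. We claim that, for $j=1,2$,
\begin{equation}\label{ker}
\frac{|X\cdot[\xi]|}{|X|^3}\le CR^3(d+d')\Gamma,\qquad
\frac{|zz'|\,[\partial_ju]^2}{|X|^3}\le CR^6dd'\,\Gamma .
\end{equation}
Both left sides are symmetric in $x,x'$, and they vanish unless one of the points
is in $B_R$. Let $x'\in B_R$. If $x\in B_{2R}$, then $|z|\le CR^3d$ and
$|z'|\le CR^3d'$. Integrating (\ref{strain}) along the segment gives
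$|X\cdot[\xi]|\le C(|z|+|z'|)|X|^2$, and $|[\partial_ju]|\le C|X|$. If
$x\notin B_{2R}$, then $|X|\ge(1+|x|)/3\ge1$, the quantity $[\partial_ju]$ is
bounded, and
\[
|X\cdot[\xi]|=|X\cdot\xi'|\le C(|z|+|z'|+|z'||X|).
\]
In both cases (\ref{ker}) follows. Since $\int\Gamma\rho'\,dx'\le2K$, Schur's test
shows that the kernel $\Gamma$ has norm at most $2K$ on $L^2(\rho\,dx)$.

\emph{Step 3: the main term.} We use $\langle Da\rangle=0$, symmetrize
(\ref{tidal}), and drop the negative part of $\nabla^2N$:
\begin{align*}
\langle F\cdot\xi\rangle
&=\lambda^2\int\rho|\xi|^2-\langle|D\xi|^2\rangle
+\frac12\iint[\xi]\cdot\nabla^2N(X)[\xi]\,dm\\
&\le\lambda^2\int\rho|\xi|^2+\sum_{j=1}^3\cQ(\xi_j).
\end{align*}
For $j=1,2$ we have $\xi_j=-z\partial_ju$. By (\ref{gs}) and (\ref{ker}), these
two components contribute at most $CR^6Kh^2$. By (\ref{basic}) and (\ref{CR}),
this is at most $CR^6K^2\lambda^{-1}\tau$.

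\emph{Step 4: the remainder.} On the support of $f_0$ we have
$|z(\lambda-v\cdot\nabla_x)^2u|\le CR^3Kd$. Together with (\ref{ker}) and
Schur's test, this gives
\begin{equation}\label{rbound}
\langle r^2\rangle^{1/2}\le CR^3Kh .
\end{equation}
Next, with $A=\nabla\xi(x)$,
\[
F=(\lambda+v\cdot\nabla_x)^2\xi
+\int\big(\nabla^2N(X)[\xi]-A\nabla N(X)\big)\rho'\,dx' .
\]
We have $[\xi]=AX+O(R|X|^2)$ and
\[
\nabla^2N(X)AX-A\nabla N(X)=-3\,\frac{X\cdot AX}{|X|^5}\,X .
\]
By (\ref{strain}), the expression in parentheses in the integral is therefore
bounded by $C|z|/|X|^2+CR/|X|$. So $|F|\le CRK$ on the support of $f_0$. For
$|x|\ge2R$ we have $F=\nabla\phi$ and $|F|\le CR|x|^{-3}$. It follows that
\[
|F|\le CR^4K\omega^{1/2},\qquad|\operatorname{div}_vF|\le CRK^{1/2}
\]
on the support of $f_0$. With (\ref{CR}) we obtain
$\|H\|_*\le CR^4K\sqrt I$. By (\ref{res}) and (\ref{rbound}), the last term of
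(\ref{exact}) is at most $CR^7K^2\lambda^{-1}\tau$.
\end{proof}

\section{Rotating discs}

We prove Theorem \ref{T2}. Increasing $K$, we may assume $K\ge\Lambda^2$. In this
section the constants depend on $K$ only.

Poisson's equation gives $\partial_z^2U=4\pi\rho-\Delta_yU\ge-2K$. So
$\partial_j^2U\ge-2K$ for each $j$. Since $-K\le U\le0$, Taylor's formula at
$x\pm e_j$ gives $|\partial_jU|\le2K$. By Gauss's theorem,
\begin{equation}\label{mass}
\int_{|x'-x|<t}\rho'\,dx'\le4Kt^2\qquad(x\in\R^3,\ t>0).
\end{equation}
Let $v_y=(v_1,v_2)$. We measure the radial motions by
\[
s^2=\langle1_{B_7}\,(y\cdot v_y)^2\rangle .
\]
If $s$ is not small, we use a bending perturbation.

\begin{lemma}\label{Lwarm}
For every $k\ge1$ there is an axisymmetric complex $\phi\in\cH$ with
\[
a_{\sqrt K}(\phi)\le Ck-4k^2s^2+Ck^6\tau .
\]
\end{lemma}

\begin{proof}
Apply Proposition \ref{Pbend} to $u=\chi(x/14)e^{ik|y|^2}$, with $\chi$ as in
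Section 2. Then $\|u\|_{C^3}\le Ck^3$, $|\zeta|\le C$ and
$|[\zeta]|\le C\min(k|X|,1)$. A dyadic decomposition and (\ref{mass}) give
\[
\iint\frac{|[\zeta]|^2}{|X|^3}\,dm
\le C\iint\min\Big(\frac{k^2}{|X|},\frac1{|X|^3}\Big)dm\le Ck .
\]
On $B_7$ we have $|v\cdot\nabla\zeta|^2=4k^2(y\cdot v_y)^2$. The claim follows
from (\ref{bend}).
\end{proof}

If $s$ is small, we use a ring-like compression. This is the mechanism of
\cite{T64}.

\begin{lemma}\label{Lcold}
There is $c_2=c_2(K)>0$ such that, for every $k\ge1$, some axisymmetric complex
$\phi\in\cH$ satisfies
\[
a_\lambda(\phi)\le Ck-k^2\big(c_2\lambda^{-2}-C\lambda^{-3}\big)+Ck^4(s+\tau)
\qquad\text{for all }\lambda\ge4\sqrt K .
\]
\end{lemma}

\begin{proof}
Let $\chi_0(y)$ be a smooth radial cutoff equal to $1$ for $|y|\le4$ and to $0$
for $|y|\ge5$. Let $0\le\vartheta\le1$ be smooth, equal to $1$ on $[-1,1]$ and
supported in $[-2,2]$. Put
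\[
\phi_0(y)=\chi_0(y)e^{ik|y|^2},\qquad\phi=\phi_0(y)\vartheta(kz).
\]
Then $\phi$ is supported in $B_6$, and $|\nabla\phi|\le Ck$. Also
$\int|\nabla\phi|^2\le Ck$ and $\|B\phi\|_*\le Ck\sqrt I$. Let
$x(t)=(y(t),z(t))$ be the orbit starting from $(x,v)$. Then
\begin{equation}\label{lap}
a_\lambda(\phi)\le Ck+\int_0^\infty e^{-\lambda t}J(t)\,dt,\qquad
J(t)=\operatorname{Re}\iint\overline{\phi(x(t))}\,B\phi .
\end{equation}

We compare $x(t)$ with the planar orbit defined by
\[
\ddot Y=-\nabla_yU(Y,0),\qquad Y(0)=y,\qquad\dot Y(0)=v_y .
\]
Put $\gamma=2\sqrt K$ and $\|a\|^2=\langle1_{B_6}|a|^2\rangle$. For orbits in the
support of $f_0$ starting in $B_6$ we have $|x(t)|\le6+\sqrt{2K}\,t$. Since $f_0$
is invariant, $\|z(t)\|\le C(1+t)^3h$. Moreover
$|\ddot y-\ddot Y|\le K(|y-Y|+|z|)$ along the orbit, so Gronwall's inequality
gives
\begin{equation}\label{planar}
\|y(t)-Y(t)\|+\|z(t)\|\le Ce^{\gamma t}h .
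\end{equation}
Replacing $\phi(x(t))$ by $\phi_0(Y(t))$ therefore changes $J(t)$ by at most
$Ck^2e^{\gamma t}\tau$. After this replacement we integrate by parts in $v$. With
$M(t)=\partial Y(t)/\partial v_y$, we obtain
\[
J(t)\le-\operatorname{Re}\big\langle\vartheta(kz)\,
\overline{\nabla\phi_0(Y(t))}\cdot M(t)\nabla\phi_0(y)\big\rangle
+Ck^2e^{\gamma t}\tau .
\]

The variational equation gives $|M(t)-t|\le Ct^2e^{\gamma t}$. Conservation of the
planar energy gives $|Y(t)-y|\le Ct$. Write $\nabla\phi_0=ik\,b\,e^{ik|y|^2}$,
where $b=2\chi_0y-ik^{-1}\nabla\chi_0$ is bounded in $C^1$ uniformly in $k$. Put
$W=|Y(t)|^2-|y|^2$. Then
\[
J(t)\le-k^2t\,\langle\vartheta(kz)|b(y)|^2\cos kW\rangle
+Ck^2e^{\gamma t}(t^2+\tau).
\]

For $t\le t_1=(2K)^{-1/2}$ the orbits stay in $B_7$. Since
$\frac d{dt}|y(t)|^2=2y(t)\cdot\dot y(t)$, the invariance of $f_0$ and
(\ref{planar}) give $\|W\|\le2ts+Ch$. For $t>t_1$ we use
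$t(1-\cos kW)\le Ct^2$. So, for all $t\ge0$,
\[
t\,\langle1_{B_6}(1-\cos kW)\rangle\le Ck(s+h)+Ct^2 .
\]
On $B_4$ we have $b=2y$ and $\vartheta(kz)|y|^2\ge|x|^2-17k^2z^2$. By
(\ref{mass}), $\int_{B_4}|x|^2\rho\ge1/(64K)$. Hence
$\langle\vartheta(kz)|b|^2\rangle\ge c_2-Ck^2h^2$ with $c_2=1/(16K)$. Using
$h^2\le h\le C\tau$, we conclude that
\[
J(t)\le-c_2k^2t+Ck^2t^2e^{\gamma t}+Ck^4e^{\gamma t}(s+\tau).
\]
Insert this in (\ref{lap}), with $\lambda\ge2\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
In Lemma \ref{Lcold}, fix $\lambda\ge4\sqrt K$ so that the coefficient
$c_2\lambda^{-2}-C\lambda^{-3}$ is positive. Then fix $k$ so that the first two
terms add up to at most $-1$. There is now $s_0=s_0(K)>0$ such that
$a_\lambda(\phi)<0$ whenever $s,\tau\le s_0$. If $s>s_0$, use Lemma \ref{Lwarm}
with $k$ chosen so that $Ck-4k^2s_0^2\le-1$. Then $a_{\sqrt K}(\phi)<0$ provided
$\tau$ is small in terms of $K$. In both cases Lemma \ref{Lcont}(c) gives a mode
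with growth rate larger than $\sqrt K\ge\Lambda$.
\end{proof}

\section{Kuzmin--Kutuzov models}

Let $0<\beta<1$, $\kappa=1-\beta^2$ and $\ell=|y|$. The potential is $U=-\Psi$,
where
\[
q=\big(\beta^2(1+\ell^2)+z^2\big)^{1/2},\qquad
\Psi^{-2}=(1+q)^2+\kappa\ell^2=|x|^2+1+\beta^2+2q .
\]
Differentiation gives
\begin{equation}\label{KKrho}
4\pi\rho=\beta^2\big(\Psi q^{-3}+\Psi^3(1+q)q^{-2}\big)\le2\beta^2\Psi q^{-3},
\end{equation}
where we used $\Psi^2q(1+q)\le1$. The mass is $1$, since $|x|\Psi\to1$ at
infinity. The distribution function is known \cite{KK,DZ}. We recover it by
Fricke's expansion \cite{F}, in a form which also bounds its Fisher information.
The constants $C$ in this section do not depend on $\beta$.

\begin{lemma}\label{LKK}
There is a bounded non-rotating galaxy $f_\beta(E,L)$ with density
(\ref{KKrho}), and
\begin{equation}\label{KKi}
\iota\le C\beta^2\Psi^{-2}q^{-4}.
\end{equation}
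\end{lemma}

\begin{proof}
Put $\sigma=1/(1+q)=\Psi(1-\kappa\ell^2\Psi^2)^{-1/2}$. As a function of $\ell$
and $\Psi$, the density is
\[
\tilde\rho(\ell,\Psi)=\frac{\beta^2}{4\pi}
\Big(\frac{\Psi\sigma^3}{(1-\sigma)^3}+\frac{\Psi^3\sigma}{(1-\sigma)^2}\Big)
=\sum_{m\ge0,\ n\ge2m+4}\rho_{mn},\qquad\rho_{mn}=c_{mn}\ell^{2m}\Psi^n,
\]
with $c_{mn}\ge0$. The series converges when $\Psi^2(1+\kappa\ell^2)<1$. At every
point of space $\Psi^2(1+\kappa\ell^2)\le(1+\beta^2)^{-1}$. Fix
$1<\theta<(1+\beta^2)^{1/2}$. Then
$\tilde\rho(\ell,\theta\Psi)\le C_\beta\Psi^4$, and so
$\rho_{mn}\le C_\beta\theta^{-n}\Psi^4$.

Let $\nu=n-m-\frac32\ge\frac52$. Let $G_{mn}(w)$ be the probability density on
$\R^3$ proportional to $w_1^{2m}(1-|w|^2)_+^\nu$. The normalizing integral is
$\pi\Gamma(m+\frac12)\Gamma(\nu+1)/\Gamma(n+1)$, and Stirling's formula gives
$G_{mn}\le Cn^2$. Take the first velocity coordinate in the azimuthal direction
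and put
\[
f_{mn}=\rho_{mn}(2\Psi)^{-3/2}G_{mn}\big(v/\sqrt{2\Psi}\big)
=\gamma_{mn}L^{2m}(-E)_+^\nu ,
\]
where the $\gamma_{mn}\ge0$ are constants. Then
$f_{mn}\le C_\beta n^2\theta^{-n}$. So $f_\beta=\sum f_{mn}$ is bounded and has
density $\rho$.

We can write $f_\beta=(-E)_+^{5/2}\mathcal P(-E,-EL^2)$, where $\mathcal P$ is a
power series with nonnegative coefficients. For $1<\theta_1<\theta$ it converges
at $(-\theta_1E,-\theta_1^2EL^2)$, for every phase point with $E<0$. Each value of
$(-E,-EL^2)$ with $E\le0$ is strictly dominated by such a point, and so lies in
the interior of the domain of convergence. Hence $f_\beta\in C^2$, and the series
can be differentiated term by term. As a function of $E$ and $L$, it is a steady
state.

Since $G=G_{mn}\in C_c^2$, we have
\begin{align*}
\int\frac{|\nabla G|^2}G&=-\int G\,\Delta\log G
=\int G\Big(\frac{2m}{w_1^2}+\frac{6\nu}{1-|w|^2}
+\frac{4\nu|w|^2}{(1-|w|^2)^2}\Big)\\
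&\le\frac{2mn}{m-\frac12}+6n+\frac{4n(n-1)}{\nu-1}\le18n .
\end{align*}
Here we used the normalizing integral with shifted exponents, and
$\nu-1\ge(n-1)/2$. By the Cauchy--Schwarz inequality, Fisher information is
subadditive. Thus
\[
\iota\le\sum\frac{9n\rho_{mn}}\Psi=9\,\partial_\Psi\tilde\rho .
\]
At fixed $\ell$ we have $\partial_\Psi q=-\Psi^{-3}/(1+q)$. So (\ref{KKrho})
gives $\partial_\Psi\tilde\rho\le6\rho\,\Psi^{-3}/(q(1+q))$, which proves
(\ref{KKi}). Finally, $q\ge\beta(1+|x|^2)^{1/2}$ and $\Psi^{-1}\le C(1+|x|)$.
Hence $\iota$ and $\nabla^2U$ are bounded for each $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
We have $|x|^{1/2}\Psi\le(1+\ell^2)^{-1/4}$ and
$\int q^{-3}dz=2\beta^{-2}(1+\ell^2)^{-1}$. So (\ref{KKrho}) gives
$\int|x|^{1/2}\rho\le C$. A change of the unit of length, independent of $\beta$,
therefore normalizes the models. It changes the bounds below only by fixed
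factors.

As a function of $(y,q)$, $\Psi$ has uniformly bounded derivatives up to second
order. Also $|\nabla q|\le1$ and $|\nabla\nabla_yq|\le C$. Hence
$|\nabla\nabla_yU|\le C$. To bound $\Theta$, note that $\Psi\le1$ and
$\rho\le z^{-2}$. The region $|X|\ge|z|/2$ contributes at most $2\Psi$ to
$|z|\int\rho'|X|^{-2}dx'$. In the remaining region $\rho'\le4z^{-2}$, so it
contributes at most $C$. Thus $\Theta\le C$.

From (\ref{KKrho}) and (\ref{KKi}),
\begin{align*}
h^2&\le C\beta^2\int\frac{dy}{(1+\ell)^4}
\int\frac{z^2\,dz}{(\beta^2+z^2)^{3/2}(1+|z|)^2}\le C\beta^2\log\frac2\beta,\\
I&\le C\beta^2\int\frac{dy}{(1+\ell)^4}\int\frac{dz}{(\beta^2+z^2)^2}
\le\frac C\beta .
\end{align*}
The factor $1+\mu(L)$ does not change $\rho$. Since
$\mu'^2\le2\|\mu''\|_\infty(1+\mu)$, the new Fisher information is at most
$4\iota+4\|\mu''\|_\infty\ell^2\rho$. This is bounded for each $\beta$, and
$\int\ell^2\rho\,\omega\le1$. So $\tau^2\le C_\mu\beta\log(2/\beta)\to0$, and
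Theorems \ref{T1}, \ref{T2} and \ref{T3} apply.
\end{proof}

\section{Discussions}

\begin{center}\textit{(a) The bound on the concentration}\end{center}

Suppose that $\rho\le K/(ab)$ on the box $|x_1|\le1$, $|x_2|\le a$, $|z|\le b$,
where $b\le a\le1$, and that $\rho=0$ elsewhere. Splitting the integrals at
$|X|=b$ and $|X|=a$ gives $\Theta\le CK\log(2/a)$. So $\Theta$ is bounded for
discs and grows at most logarithmically for ribbons and needles. Some restriction
on $\Theta$ is necessary. A stable spherical galaxy of very small radius is
normalized and has small $h$ and $\tau$.

\begin{center}\textit{(b) Comparison with the local theory}\end{center}

For a sheet of zero thickness with surface density $\Sigma$ and horizontal
dispersion $\sigma$, the relation $\lambda^2=k^2\sigma^2-2\pi\Sigma|k|$ of
\cite{T66} gives instability at short wavelengths. The argument of Lemma
\ref{Lwarm} is a global version of this. Theorem \ref{T1} works differently. By
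(\ref{wave}), equilibrium already forces the centrifugal term to win at the
wavelength of the whole system. This matters for a needle, where both terms of
$\cQ$ may be logarithmically large. We do not claim that the bending mode is the
fastest one. In the simulations of \cite{SV}, lopsided and bar modes grow faster.

\begin{center}\textit{(c) Open questions}\end{center}

(i) We prove that a limit of thinness exists, but we do not determine its value.
The constants and the exponent in (\ref{crit}) are far from sharp, and they do not
give the observed ratio $3:1$.

(ii) The Fisher information is used to control the remainder in (\ref{exact}). We
do not know whether the hypothesis on $I$ in Corollary \ref{C1} can be removed.

(iii) Tumbling triaxial bars are not covered. For them the dispersion operators
need not be self-adjoint, and a negative direction does not by itself give a
growing mode.

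\section{Appendix}

We prove Theorem \ref{T3} by the classical invariant cone argument. The orbits may
have large Lyapunov exponents, so we avoid differentiating the perturbation. We
use the following result of Lions and Perthame \cite{LP} and Loeper \cite{Lo}. For
nonnegative data in $L^1\cap L^\infty$ with bounded velocity support, (\ref{VP})
has a unique global weak solution whose density is bounded on bounded time
intervals. The force is then log-Lipschitz, and the solution is transported by its
measure preserving characteristic flow. Below, $\|\cdot\|$ is the norm of
$L^1(\R^6)$ or the corresponding operator norm.

Put $\cB g=\nabla U_g\cdot\nabla_vf_0$. Then
\[
\cB g=\iint\mathcal K(x')g(x',v')\,dx'\,dv',\qquad
\mathcal K(x')=\nabla N(\cdot-x')\cdot\nabla_vf_0\in L^1(\R^6).
\]
We have $\int|\nabla_vf_0|\,dv\le(\rho\iota)^{1/2}\in L^2\cap L^4$ and
$\nabla N\in L^{4/3}+L^2$. So $\mathcal K:\R^3\to L^1$ is uniformly continuous and
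tends to zero at infinity. Its range is relatively compact, and hence $\cB$ is
compact. The solution group $S(t)$ of (\ref{LVP}) satisfies
\[
S(t)=T(t)+\int_0^tT(t-t')\cB S(t')\,dt' ,
\]
so $S(t)-T(t)$ is compact.

\begin{lemma}\label{Lstep}
For each $n>0$ there is $\varepsilon_n>0$ with the following property. If $f_0+g$
is a solution of (\ref{VP}) as above and $\|\nabla U_g\|_\infty\le\varepsilon_n$
on $[0,n]$, then
\[
\|g(n)-S(n)g(0)\|\le3\|g(0)\| .
\]
\end{lemma}

\begin{proof}
Let $\tilde T(t,t')$ be the isometries of $L^1$ induced by the flow in the
potential $U+U_g$. Then
\[
g(t)=\tilde T(t,0)g(0)+\int_0^t\tilde T(t,t')\cB g(t')\,dt' ,
\]
and in particular
\begin{equation}\label{apriori}
\|g(t)\|\le e^{\|\cB\|t}\|g(0)\| .
\end{equation}
Put $V(t,t')=\tilde T(t,t')-T(t-t')$, so that $\|V\|\le2$. Since $\nabla^2U$ is
bounded, the two flows differ by at most $C_n\varepsilon_n$, uniformly in phase
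space. Let $\varepsilon_n\to0$. Then $\|\cB V\|\to0$ by the uniform continuity of
$\mathcal K$. Also $V\to0$ strongly, and so $\|V\cB\|\to0$ by compactness. Both
limits are uniform for $0\le t'\le t\le n$. The function
$e(t)=g(t)-S(t)g(0)-V(t,0)g(0)$ satisfies
\[
e(t)=\int_0^tV(t,t')\cB g(t')\,dt'
+\int_0^tT(t-t')\cB\big(e(t')+V(t',0)g(0)\big)\,dt' .
\]
By Gronwall's inequality, $\|e(n)\|\le\|g(0)\|$ when $\varepsilon_n$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The operator $S(1)$ is an isometry plus a compact operator, and it has an
eigenvalue larger than $1$. So its spectrum of maximal modulus consists of finitely
many isolated eigenvalues of finite multiplicity. Let $\Pi$ be their Riesz
projection, which is real, and put $p=1+\|\Pi\|$. For a large integer $n$ there is
$Q\ge32p$ such that
\[
\|S(n)g\|\ge Q\|g\|\ \text{ on }\operatorname{ran}\Pi,\qquad
\|S(n)g\|\le\tfrac12Q\|g\|\ \text{ on }\ker\Pi .
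\]
Let $\mathcal C=\{g:\|(1-\Pi)g\|\le\|\Pi g\|\}$. If $g\in\mathcal C$ and
$\|\tilde g-S(n)g\|\le3\|g\|$, then
\[
\|\Pi\tilde g\|\ge(Q-6p)\|\Pi g\|,\qquad
\|(1-\Pi)\tilde g\|\le(\tfrac12Q+6p)\|\Pi g\| .
\]
Hence
\begin{equation}\label{cone}
\tilde g\in\mathcal C,\qquad\|\Pi\tilde g\|\ge2\|\Pi g\| .
\end{equation}

The set $Z=\{f_0=0\}$ is invariant under $\Phi_t$, and $\nabla_vf_0=0$ on it. So
$\|1_ZS(t)g\|=\|1_Zg\|$. Since $S(-t)\to0$ on $\operatorname{ran}\Pi$ as
$t\to\infty$, the elements of $\operatorname{ran}\Pi$ vanish on $Z$. By
approximation, there is a nonzero $g_0\in C_c^\infty(\{f_0>0\})$ in $\mathcal C$.

Let $f_0+g$ be the solution with data $f_0+\delta g_0$, and put $g^j=g(jn)$. Along
its characteristics, the quantity $(|v|^2+2U+2\sup|U|+1)^{1/2}$ changes at a rate
of at most $\|\nabla U_g\|_\infty$. Thus, as long as
$\int_0^t\|\nabla U_g\|_\infty\le1$, the velocity support and $\|\rho_g\|_\infty$
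are bounded independently of $\delta$. In that case
\begin{equation}\label{interp}
\|\nabla U_g\|_\infty\le C\|\rho_g\|_{L^1}^{1/3}\|\rho_g\|_\infty^{2/3}
\le C\|g\|^{1/3}.
\end{equation}

Fix a small $\theta>0$. Suppose that $g^0,\dots,g^j$ lie in $\mathcal C$, that
$\|\Pi g^i\|$ at least doubles at each step, and that $\|\Pi g^j\|<\theta$. By
(\ref{apriori}), $\|g(t)\|\le C_n2^{i-j}\theta$ on $[in,(i+1)n]$ for $i\le j$. Sum
the geometric series in (\ref{interp}). A continuity argument gives
\[
\int_0^{(j+1)n}\|\nabla U_g\|_\infty\,dt
+\sup_{[0,(j+1)n]}\|\nabla U_g\|_\infty\le C_n\theta^{1/3}
<\min(1,\varepsilon_n).
\]
So Lemma \ref{Lstep} and (\ref{cone}) apply to the next step. By induction, for
small $\delta$ there is $J\le C|\log\delta|$ such that
\[
g^J\in\mathcal C,\qquad\theta/p\le\|g^J\|\le C_n\theta .
\]

Finally, let $g_*=f_0(Ox+b,Ov)-f_0$. If $\|g^J-g_*\|\ge\|g^J\|$, the required lower
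bound holds. Otherwise $\|g_*\|\le2\|g^J\|$. Now $f_0+g_*$ is a steady solution, and
(\ref{interp}) holds for $g_*$. For small $\theta$, Lemma \ref{Lstep} gives
$\|S(n)g_*\|\le4\|g_*\|$. Hence
\[
\|\Pi g_*\|\le\frac{4p}Q\|g_*\|\le\frac14\|g^J\| .
\]
Since $\|\Pi g^J\|\ge\frac12\|g^J\|$, we obtain
$p\|g^J-g_*\|\ge\frac14\|g^J\|$. The theorem follows with $t=Jn$ and
$\theta_0=\theta/(4p^2)$.
\end{proof}

\end{document}
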